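\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\e}{\mathbf{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Dimer densities in three dimensions:\\ the Coulomb phase of the sodalite lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Close-packed dimers on three-dimensional bipartite lattices are predicted to have a \emph{Coulomb phase}, in which the oriented dimer density fluctuates like a Gaussian divergence-free field. We prove this for the uniform dimer model on the sodalite lattice, a three-dimensional analogue of the honeycomb lattice. The density field converges to a non-zero multiple of the divergence-free white noise, its structure factor has an isotropic pinch point, and its correlations are asymptotic to the interaction of two dipoles. The proof uses neither an exact solution nor a small parameter.
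\end{abstract}

\section{Introduction}

\subsection{The dimer model on the sodalite lattice}\label{sec:lattice}

A \emph{dimer configuration} of a graph is a perfect matching. One of the best understood examples is the honeycomb lattice, which is dual to the triangles cut out of the plane by three families of parallel mirrors. We study the graph given by the same construction in space.

Call \emph{roots} the twelve vectors $\pm\e_i\pm\e_j$, $i\neq j$, of $\RR^3$. A \emph{mirror} is a plane $\{\alpha\cdot x=4j\}$, where $\alpha$ is a root and $j\in\ZZ$. The mirrors cut $\RR^3$ into congruent tetrahedra, and $\GG$ is the dual graph of this tiling. Its vertices are the points of $\ZZ^3$ whose coordinates are, in some order, odd, $0$ modulo $4$, and $2$ modulo $4$. Two vertices are adjacent when their distance is $\sqrt2$. This is the \emph{sodalite lattice}, formed by the edges of Kelvin's tiling of space by truncated octahedra. We use the following elementary facts.

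\begin{itemize}
\item $\GG$ is $4$-regular and bipartite. Each edge meets exactly one mirror, which is its perpendicular bisector. The reflection in a mirror preserves $\GG$ and exchanges black and white vertices.
\item These reflections generate the group $W_0\ltimes\Lambda$. Here $W_0$, of order $24$, is generated by the reflections fixing the origin, and $\Lambda$ is the lattice spanned by the vectors $4\alpha$. Its covolume is $128$.
\item Each edge lies on exactly one \emph{square}, that is, one cycle of length four. A vertex $v$ whose $i$th coordinate is odd lies on two squares, centred at $v\pm\e_i$.
\item $\GG$ is also invariant under signed permutations of the coordinates and translation by $(2,2,2)$. Its symmetries act transitively on vertices. Those fixing a vertex permute its four edges in all eight ways compatible with the two squares.
\end{itemize}

For $z\in(0,1]$, give each matching of a finite subgraph a weight $z$ per uncovered vertex. The resulting measures have an infinite volume limit $\mu_z$, which is the unique Gibbs measure of the monomer--dimer model \cite{HL72,vdB}. \emph{Throughout the paper, $\mu$ is any limit point of $\mu_z$ as $z\to0$.}

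The measure $\mu$ is carried by dimer configurations (see lemma~\ref{lem:contr}) and has all the symmetries of $\GG$. It is a Gibbs measure for the uniform dimer model. It also has maximal entropy among $\Lambda$-invariant measures on dimer configurations: by the variational principle, $\mu_z$ has at least the entropy of any such measure, and entropy is upper semicontinuous.

\subsection{Scaling limits of dimer densities}

On planar graphs, Kasteleyn's determinants give a detailed picture of the fluctuations. Kenyon \cite{Kenyon} proved that the domino height function converges to the Gaussian free field. Boutillier \cite{Bou} proved that, in a generic liquid phase, the density of a pattern converges to a derivative of this field plus a white noise, and he interpreted the covariance as an energy of interaction between magnetic dipoles. The convergence of the height function survives weak interactions \cite{GMT}.

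In three dimensions there is no Kasteleyn determinant and no height function, but the dipoles still make sense. Huse, Krauth, Moessner and Sondhi \cite{HKMS} predicted that dimers, oriented from black to white, coarse-grain to a Gaussian magnetic field; see also the review \cite{Henley}. The rigorous results concern other aspects of the model. Chandgotia, Sheffield and Wolfram \cite{CSW} proved a large deviation principle for this field on $\ZZ^3$, and Kenyon and Wolfram \cite{KW} found limit shapes when the multiplicity of the vertices goes to infinity. Long-range order of monomers on hypercubic lattices is due to Salmhofer and Seiler \cite{SS} and Taggi \cite{Taggi}, see also \cite{KTW}, and it yields macroscopic loops in the double dimer model \cite{QT}. To our knowledge, the scaling limit of the fluctuations had not been identified for close-packed dimers on any three-dimensional lattice.

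Let $n_e$ be the indicator of the edge $e$. To a square $Q$ with centre $x_Q$ we attach the \emph{dipole}
\[
D_Q=\sum_{e=bw\subset Q}n_e\,(w-b)\in\RR^3,
\]
where $b$ is the black end of $e$ and $w$ the white one. It has mean zero. The \emph{oriented density field} acts on $a\in C_c^\infty(\RR^3;\RR^3)$ by
\[
B^\epsi(a)=\epsi^{3/2}\sum_Q a(\epsi x_Q)\cdot D_Q .
\]

For $x\in\Lambda$, let $V_x$ be the sum of the dipoles whose centre lies in the Voronoi cell of $x$. A dipole on the boundary of several cells is shared equally among them. Let $\Lambda^*=\{k: k\cdot\Lambda\subset2\pi\ZZ\}$. The \emph{structure factor} is the matrix-valued function on $\TT=\RR^3/\Lambda^*$ with Fourier series
\[
S(k)=\frac1{128}\sum_{x\in\Lambda}e^{-ik\cdot x}\,\EE[V_0V_x^{T}].
\]

\subsection{The divergence-free white noise}

Let $\Pi$ be the orthogonal projection of $L^2(\RR^3;\RR^3)$ onto divergence-free fields. It is the Fourier multiplier $\Pi(k)=I-kk^T/|k|^2$. The \emph{divergence-free white noise} is the centred Gaussian field with covariance
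\[
(a,\Pi a')=\int a\cdot a'\,\ud x-\iint\frac{\dv a(x)\,\dv a'(y)}{4\pi|x-y|}\,\ud x\,\ud y .
\]
Its planar counterpart is the gradient of the Gaussian free field, turned by a right angle.

\subsection{Statement of the results and plan of the paper}

\begin{theorem}\label{thm:main}
There is a constant $\kappa\in(0,\infty)$ such that, under $\mu$, the field $B^\epsi$ converges to $\sqrt\kappa$ times the divergence-free white noise as $\epsi\to0$. Precisely, for all test fields $a_1,\dots,a_n$, the vector $(B^\epsi(a_i))_{i\le n}$ converges in law, with all its moments, to the centred Gaussian vector with covariance $\kappa\,(a_i,\Pi a_j)$.
\end{theorem}

The covariance also converges without test functions.

\begin{theorem}\label{thm:dipole}
Under $\mu$, the structure factor is bounded, and continuous on $\TT\setminus\{0\}$. With the same constant $\kappa$,
\begin{align}
S(k)&=\kappa\Bigl(I-\frac{kk^T}{|k|^2}\Bigr)+o(1) &&\text{as } k\to0,\label{eq:pinch}\\
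\frac{\EE[V_0V_x^T]}{128^2}&=\kappa\,\frac{3xx^T-|x|^2I}{4\pi|x|^5}+o(|x|^{-3}) &&\text{as } |x|\to\infty .\label{eq:dipole}
\end{align}
\end{theorem}

The choice of lattice matters. Our proof needs mirrors meeting at $60$ degrees, and it does not cover $\ZZ^3$, where the planes bisecting edges are parallel or orthogonal. We do not treat densities of general patterns, and we have no formula for $\kappa$.

Section~\ref{sec:mirrors} collects the consequences of reflection positivity, including a Gaussian upper bound for the dipoles. Section~\ref{sec:second} identifies the limit of the second moment, with some $\kappa\ge0$. In section~\ref{sec:higher} we prove a mixing inequality valid at every scale, and deduce that the limit is Gaussian. In section~\ref{sec:positive} we show that monomers have long-range order on $\GG$, through an explicit computation, and deduce that $\kappa>0$.

Several tools are borrowed. Reflection positivity of dimers goes back to Heilmann and Lieb \cite{HL79}, multiple reflections to Glimm and Jaffe \cite{GJ}, and infrared bounds to Fr\"ohlich, Simon and Spencer \cite{FSS}. Infrared bounds for monomers appear in \cite{SS,Taggi,KTW}. As in the corrected version of \cite{Taggi}, dimension three requires a sharpened one. Qiu \cite{Qiu} uses mirrors in non-orthogonal directions to obtain isotropy of two-point functions in spin models. Spectral representations lead to Gaussian limits for planar height models in \cite{DKLM,OAI}. Our mixing inequality is inspired by the sliding-scale infrared bound of Aizenman and Duminil-Copin \cite{ADC}.

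\section{The Gibbs measure and its mirrors}\label{sec:mirrors}

In this section $z>0$, and expectations refer to $\mu_z$. The constants $C,c$, and those implied by $O(\cdot)$ and $\lesssim$, never depend on $z$.

\subsection{Monomer correlations}

Let $Z(H)$ be the total weight of the matchings of a finite graph $H$. We use the following facts from \cite{HL72,vdB}. For every finite set $A$ of vertices, the limit
\[
\rho(A)=\lim_{H\uparrow\GG}Z(H\setminus A)/Z(H)
\]
exists and does not depend on the exhaustion. For fixed $z$, the difference $\rho(A\cup A')-\rho(A)\rho(A')$ decays exponentially when $A'$ is translated away from $A$. Clearly $0\le\rho(A)\le z^{-|A|}$.

Introduce commuting variables $\psi_v$, indexed by vertices, with $\psi_v^2=0$. Put $\psi_A=\prod_{v\in A}\psi_v$, so that $\psi_e=\psi_b\psi_w$ for an edge $e=bw$. Extend $\langle\psi_A\rangle=\rho(A)$ linearly to all polynomials. In a finite graph $H$, the number $Z(H)\langle F\rangle$ is the coefficient of $\prod_{v\in H}\psi_v$ in
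\begin{equation}\label{eq:coef}
F\prod_v(1+z\psi_v)\prod_e(1+\psi_e).
\end{equation}

An \emph{observable} is a function of finitely many $n_e$. We write it as a multilinear polynomial and replace $n_e$ by $\psi_e$. Then $\EE[F]=\langle F\rangle$, and products are respected when the factors depend on disjoint sets of edges.

\subsection{Reflection positivity}

Let $M$ be a mirror with reflection $\theta$, and choose one of its sides as the upper one. A polynomial or observable is \emph{above} $M$ if all the vertices it involves are. For such $F,G$, put
\[
(F,G)_M=\langle\theta\bar F\cdot G\rangle,\qquad \|F\|_M^2=(F,F)_M .
\]
Let $E$ be a finite set of edges crossing $M$. For $A\subset E$, denote by $A^-$ and $A^+$ the sets of lower and upper endpoints. To a matrix $U$ indexed by the subsets of $E$ we associate the polynomial
\[
[U]=\prod_{e\in E}(1-\psi_e)\sum_{A,A'\subset E}U(A,A')\,\psi_{A^-}\psi_{A'^+}.
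\]
For disjoint sets of edges, $[U\otimes U']=[U][U']$. We write $\|U\|$ for the operator norm.

\begin{lemma}\label{lem:RP}
The form $(\cdot,\cdot)_M$ is positive semidefinite, and
\[
|\langle\theta\bar F\,[U]\,G\rangle|\le\|U\|\,\|F\|_M\|G\|_M .
\]
\end{lemma}

\begin{proof}
Work in a finite symmetric graph $H$. In \eqref{eq:coef}, the product over crossing edges equals $\sum_A\psi_{A^-}\psi_{A^+}$. Since $(1-\psi_e)(1+\psi_e)=1$, multiplication by $[U]$ turns it into $\sum_{A,A'}(U\otimes I)(A,A')\psi_{A^-}\psi_{A'^+}$. The coefficient now factorizes over the two sides:
\[
Z(H)\langle\theta\bar F[U]G\rangle=\sum_{A,A'}\overline{f(A)}\,(U\otimes I)(A,A')\,g(A'),
\]
where $f$ and $g$ are the images of $F$ and $G$ under one linear map. Taking $U=I$ gives $Z(H)\|F\|_M^2=\sum_A|f(A)|^2$. Both claims follow, and they persist as $H\uparrow\GG$.
\end{proof}

An observable satisfies $\|G\|_M\le\|G\|_2$. Hence, for observables $F$ and $G$ on opposite sides of $M$,
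\begin{equation}\label{eq:CS}
|\EE[FG]|\le\|F\|_M\|G\|_2 .
\end{equation}

Now fix a root $\alpha$, and let $M_j=\{\alpha\cdot x=4j\}$, with reflection $\theta_j$. Let $F$ be a polynomial between $M_j$ and $M_{j+1}$. The map $\mathsf AG=FG$ sends polynomials above $M_{j+1}$ to polynomials above $M_j$. Its adjoint for the two forms is $\mathsf A^*G'=\theta_{j+1}(\bar F\,\theta_jG')$. Put
\[
N(F)=\sup_G\ \limsup_{n\to\infty}\ (G,(\mathsf A^*\mathsf A)^nG)_{M_{j+1}}^{1/2n}.
\]
The inner product here is the value of $\langle\cdot\rangle$ on a product of $2n$ reflected copies of $F$ or $\bar F$ in consecutive slabs, with a copy of $G$ or $\bar G$ at each end. In particular $N(1)\le1$.

\begin{lemma}\label{lem:multi}
If $U$ is attached to $M_{j+1}$ and $G$ is above $M_{j+1}$, then
\[
\|F[U]G\|_{M_j}\le N(F)\,\|U\|\,\|G\|_{M_{j+1}}.
\]
Consequently, for finitely many $U_j$ attached to $M_j$ and $F_j$ between $M_j$ and $M_{j+1}$,
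\begin{equation}\label{eq:multi}
\Bigl|\Bigl\langle\prod_j[U_j]F_j\Bigr\rangle\Bigr|\le\prod_j\|U_j\|\,N(F_j).
\end{equation}
\end{lemma}

\begin{proof}
When $n$ is a power of two, repeated use of the Cauchy--Schwarz inequality gives
\[
\|\mathsf AG\|^2\le\|G\|^{2-2/n}(G,(\mathsf A^*\mathsf A)^nG)^{1/n}.
\]
So $\mathsf A$ and $\mathsf A^*$ have norm at most $N(F)$. For $G'$ above $M_j$ we have
\[
(G',F[U]G)_{M_j}=\langle\theta_{j+1}\overline{\mathsf A^*G'}\,[U]\,G\rangle,
\]
and lemma~\ref{lem:RP} gives the first claim. The second follows by induction from the top slab down.
\end{proof}

\subsection{Two Gaussian bounds}

\begin{proposition}\label{prop:subgauss}
For every finitely supported family of vectors $h_Q\in\RR^3$,
\[
\EE\exp\Bigl(\sum_Qh_Q\cdot D_Q\Bigr)\le\exp\Bigl(C\sum_Q|h_Q|^2\Bigr).
\]
In particular $\|\sum h_Q\cdot D_Q\|_q\le C_q(\sum|h_Q|^2)^{1/2}$ for all $q<\infty$, and $|S(k)|\le C$. The same holds under $\mu$.
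\end{proposition}

\begin{proof}
Opposite edges $e,e'$ of a square carry opposite vectors $w-b$. They are exchanged by the mirror bisecting the other two edges $f,g$. So $h_Q\cdot D_Q$ is a sum of two terms $t(n_e-n_{e'})$ with $|t|\le\sqrt2|h_Q|$. By H\"older's inequality we may keep only the terms whose mirror has one given direction.

Put $u=\exp(t)-1$ and $u'=\exp(-t)-1$. The observable $\exp(t(n_e-n_{e'}))$ is the polynomial $(1+u\psi_e)(1+u'\psi_{e'})$. Its product with $(1+\psi_f)(1+\psi_g)$ is
\[
1+\psi_f+\psi_g+u\psi_e+u'\psi_{e'}+(1+uu')\psi_f\psi_g .
\]
It therefore equals $[U]$ for $E=\{f,g\}$, where $U$ is the identity on the indices $\{f\},\{g\}$. On the indices $\emptyset,\{f,g\}$ it is, up to transposition,
\[
\begin{pmatrix}1&u\\u'&1+uu'\end{pmatrix}=I+t\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(t^2)\qquad(t\to0).
\]
The linear term is antisymmetric, and $\|U\|\le e^{C|t|}$ for large $t$. Hence $\|U\|\le e^{Ct^2}$ for all $t$. Distinct squares have disjoint edges, so \eqref{eq:multi} applies with every $F_j=1$.
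\end{proof}

The next bound treats all directions of mirrors at once, with no loss in the constant.

\begin{lemma}\label{lem:contr}
Let $U_e$ be $2\times2$ matrices of norm at most $1$, attached to finitely many distinct edges. Then $|\langle\prod_e[U_e]\rangle|\le1$. In particular $\rho(A)\le1$ for all $A$.
\end{lemma}

\begin{proof}
Let $\gamma\ge1$ be the least constant such that every product of $n$ such factors satisfies $|\langle\prod[U_e]\rangle|\le\gamma^n$. It is finite because $\rho(A)\le z^{-|A|}$.

For an edge $e=vv'$, each of $\psi_v$, $\psi_{v'}$, $\psi_e$ equals $[U_e]$ for a matrix with a single entry $1$. So every monomial is a product of such factors. If the monomial lies on one side of a mirror, the edges can be chosen on that side.

Given a product of $n$ factors, choose among the six directions of mirrors one that bisects at least $n/6$ of its edges. Let $F_j$ be the product of the $n_j$ remaining factors in the $j$th slab. Expanding $G$ in monomials in the definition of $N$ gives $N(F_j)\le\gamma^{n_j}$. By \eqref{eq:multi}, $|\langle\prod[U_e]\rangle|\le\gamma^{5n/6}$. Thus $\gamma\le\gamma^{5/6}$, and $\gamma=1$.
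\end{proof}

A vertex $v$ is thus uncovered with probability $z\rho(v)\le z$. We fix a sequence $z\to0$ along which $\mu_z\to\mu$ and all the numbers $\rho(A)$ converge. We refer to the limit as the case $z=0$. Lemma~\ref{lem:RP} and \eqref{eq:CS} remain true there.

\subsection{Spectral representation}

An observable has \emph{range} $r$, an integer $r\ge1$, if its edges lie in the ball of radius $r$ about the origin. Write $G_x$ for the translate of $G$ by $x\in\Lambda$. For real observables put
\[
S_{F,G}(k)=\sum_{x\in\Lambda}e^{-ik\cdot x}\Cov(F,G_x),\qquad S_F=S_{F,F}\ge0 .
\]

Fix a root $\alpha$, and let $\theta$ be the reflection in $\alpha^\perp$. The \emph{level} $\ell(x)=\alpha\cdot x/4$ maps $\Lambda$ onto $\ZZ$. We describe $k$ by
\[
s=s_\alpha(k)=2\alpha\cdot k
\]
and by its projection $p$ on $\alpha^\perp$, so that $k\cdot x=s\,\ell(x)+p\cdot x$. Then
\[
S_{F,G}=\sum_jC_je^{-ijs},\qquad C_j=\sum_{\ell(x)=j}e^{-ip\cdot x}\Cov(F,G_x).
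\]
The line through $k$ in the direction $\alpha$ closes up to a circle in $\TT$. Let $L_F=L_F^\alpha(k)$ be the average of $S_F$ over this circle. By the Cauchy--Schwarz inequality, $|C_j|\le\sqrt{L_FL_G}$.

\begin{lemma}\label{lem:spec}
Let $F,G$ have range $r$, each being even or odd under $\theta$. For every $p$ there is a measure $\nu_{F,G}$ on $(-1,1)$ such that
\begin{equation}\label{eq:spec}
S_{F,G}=\sum_{|j|<2r}C_je^{-ijs}+\int\Bigl(\frac{e^{-2irs}}{1-\lambda e^{-is}}\pm\frac{e^{2irs}}{1-\lambda e^{is}}\Bigr)\ud\nu_{F,G}(\lambda),
\end{equation}
where the sign is the product of the parities. The measure $\nu_{F,F}$ is positive if $F$ is even and negative if $F$ is odd, and its total variation is at most $L_F$. On every Borel set, $|\nu_{F,G}|^2\le|\nu_{F,F}|\,|\nu_{G,G}|$.
\end{lemma}

\begin{proof}
On centred complex observables consider the Hermitian form
\[
(F,G)_p=\sum_{\ell(x)=0}e^{-ip\cdot x}\,\EE[\theta\bar F\,G_x].
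\]
It is positive semidefinite on observables above $\alpha^\perp$: apply lemma~\ref{lem:RP} to $\sum e^{-ip\cdot x}F_x$, summed over a large box of level $0$.

Choose $x_0\in\Lambda$ of level $1$ and put $TG=e^{-ip\cdot x_0}G_{x_0}$. Since $\theta x_0$ has level $-1$ and $p\cdot\theta x_0=p\cdot x_0$,
\[
(T^iF,T^jG)_p=\sum_{\ell(x)=i+j}e^{-ip\cdot x}\,\EE[\theta\bar F\,G_x].
\]
So $T$ is symmetric, and $(G,T^nG)_p\to0$. As in lemma~\ref{lem:multi}, $T$ defines a self-adjoint contraction of the Hilbert space of observables above $\alpha^\perp$. It has no eigenvalue $\pm1$.

If $F,G$ are centred and of range $r$, then $T^rF$ and $T^rG$ belong to this space. For $j\ge2r$, the coefficient $C_j$ equals $(T^rF,T^{j-2r}T^rG)_p$ times the parity of $F$. In particular $(T^rF,T^rF)_p\le L_F$. By symmetry, $C_{-j}=\pm C_j$. Apply the spectral theorem and sum the geometric series.
\end{proof}

Let $P_\lambda(s)=(1-\lambda^2)/|1-\lambda e^{is}|^2$ be the Poisson kernel. For $F=G$ the integrand in \eqref{eq:spec} is
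\begin{equation}\label{eq:poisson}
1+P_\lambda(s)+2\Re\frac{e^{2irs}-1}{1-\lambda e^{is}} .
\end{equation}
We have $|1-\lambda e^{is}|\ge|\sin s|$ and $|e^{2irs}-1|\le2r|\sin s|$. Therefore
\[
S_F=\int P_\lambda(s)\,\ud\nu_{F,F}+O(rL_F).
\]
This gives three inequalities for an observable of range $r$:
\begin{align}
S_F(k)&\lesssim\bigl(r+|\sin s|^{-1}\bigr)L_F(k)&&\text{for every }F,\label{eq:any}\\
S_F(k)&\lesssim rL_F(k)&&\text{for odd }F,\label{eq:odd}\\
S_F(k)&\lesssim\max(1,s'^2/s^2)\bigl(S_F(k')+rL_F(k)\bigr)&&\text{for even }F.\label{eq:even}
\end{align}
In \eqref{eq:even}, $k'-k$ is parallel to $\alpha$, $s'=s_\alpha(k')$, and $|s|,|s'|\le1$. It follows from $|1-\lambda e^{is}|^2=(1-\lambda)^2+4\lambda\sin^2(s/2)$. For \eqref{eq:any}, apply \eqref{eq:spec} to the even and odd parts of $F$, and use $L_{\theta F}=L_F$.

\section{Convergence of the second moment}\label{sec:second}

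In this section we prove the following statement. The strict positivity of $\kappa$ is left to section~\ref{sec:positive}.

\begin{proposition}\label{prop:second}
The conclusions of theorem~\ref{thm:dipole} hold for some $\kappa\ge0$. Moreover, for all test fields, $\EE_\mu[B^\epsi(a)B^\epsi(a')]\to\kappa(a,\Pi a')$.
\end{proposition}

\subsection{Regularity of the structure factor}

The roots lying outside any given plane through the origin generate the lattice $\Lambda/4$. It suffices to check this for the planes $x_3=0$ and $x_1+x_2+x_3=0$. The corresponding functions $\sin s_\beta(k)$ therefore vanish simultaneously only on $\Lambda^*$, where their differentials span. By compactness, for every plane $\mathcal P$ through the origin,
\begin{equation}\label{eq:roots}
\max_{\beta\notin\mathcal P}|\sin s_\beta(k)|\ge c\,\dist(k,\Lambda^*).
\end{equation}
In particular, at every $k$, three linearly independent roots satisfy this lower bound.

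\begin{lemma}\label{lem:reg}
Under $\mu$, the function $S$ has the following properties.
\begin{enumerate}
\item[(i)] For each root $\alpha$ and each $p$, it extends holomorphically in $s=s_\alpha$ to the set $\{\Re s\notin\pi\ZZ,\ |\Im s|<1\}$. There $|S|\le C|s-s_0|/|\Re s-s_0|$, where $s_0$ is a nearest point of $\pi\ZZ$.
\item[(ii)] $|\partial_\alpha^nS(k)|\le C_n|\sin s_\alpha(k)|^{-n}$, and $|\nabla S(k)|\le C/\dist(k,\Lambda^*)$.
\item[(iii)] If $v\perp\alpha$, then $v^TS(t\alpha)v$ has a limit as $t\downarrow0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $z>0$. Since $\theta$ exchanges colours, $\alpha\cdot V_0$ is even and $v\cdot V_0$ is odd for $v\perp\alpha$. For such a component $F$, the function $S_F$ is bounded by proposition~\ref{prop:subgauss}. Evaluating $\int P_\lambda(s)\ud\nu_{F,F}$ at $s=0$ and $s=\pi$, and using the last claim of lemma~\ref{lem:spec}, we obtain for any two components
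\begin{equation}\label{eq:moment}
\int\frac{\ud|\nu_{F,G}|}{1-|\lambda|}\le C .
\end{equation}

Let $0<|\Re s|\le\pi/2$ and $|\Im s|<1$, and put $\zeta=e^{\pm is}-1$. Then
\[
|e^{\pm is}-\lambda|\ge(1-\lambda)\frac{|\Im\zeta|}{|\zeta|}\ge c(1-\lambda)\frac{|\Re s|}{|s|}.
\]
The same holds around $s_0=\pi$ with $\lambda$ replaced by $-\lambda$. So \eqref{eq:spec} and \eqref{eq:moment} give (i). Cauchy's estimates and \eqref{eq:roots} give (ii).

Next take $F=v\cdot V_0$, $p=0$ and $0<s<s'\le1$. By \eqref{eq:moment}, the last term of \eqref{eq:poisson} contributes $O(s')$ at both points. The kernel $P_\lambda$ is decreasing on $[0,1]$ for $\lambda\ge0$, and uniformly Lipschitz there for $\lambda<0$. Since $\nu_{F,F}\le0$, we get
\begin{equation}\label{eq:mono}
S_F(s)\le S_F(s')+Cs' .
\end{equation}

As $z\to0$ the Fourier coefficients of $S$ converge. By (ii), $S$ converges locally uniformly off $\Lambda^*$. By Vitali's theorem, (i) and (ii) pass to the limit. So does \eqref{eq:mono}, which implies (iii).
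\end{proof}

We fix a root $\alpha$ and a unit vector $v\perp\alpha$, and \emph{define} $\kappa$ as the limit in (iii).

By (ii), every sequence $\epsi\to0$ has a subsequence along which $S(\epsi k)$ converges, locally uniformly on $\RR^3\setminus\{0\}$, to a bounded non-negative Hermitian matrix $S_*(k)$. We have to prove that $S_*=\kappa\Pi$.

By proposition~\ref{prop:subgauss}, $B^\epsi(a)$ differs from $\epsi^{3/2}\sum_xa(\epsi x)\cdot V_x$ by $O(\epsi)$ in $L^2$. So, along the subsequence,
\begin{equation}\label{eq:plancherel}
\EE[B^\epsi(a)B^\epsi(a')]\to\int\hat a(k)^TS_*(k)\,\hat a'(-k)\,\frac{\ud k}{(2\pi)^3}.
\end{equation}

\subsection{The conservation law}

Let $\varphi\in C_c^\infty(\RR^3)$. For a vertex $v$ whose $i$th coordinate is odd, put
\[
\tilde\varphi(v)=\varphi(\epsi v)-\tfrac12\epsi^2\,\partial_i^2\varphi(\epsi v).
\]
If $v$ lies on the square $Q$, then $v=x_Q\pm\e_i$. By Taylor's formula,
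\[
\tilde\varphi(v)=\varphi(\epsi x_Q)+\epsi(v-x_Q)\cdot\nabla\varphi(\epsi x_Q)+O(\epsi^3).
\]
Hence
\begin{equation}\label{eq:gradient}
\sum_{e=bw\subset Q}n_e\bigl(\tilde\varphi(w)-\tilde\varphi(b)\bigr)=\epsi\,\nabla\varphi(\epsi x_Q)\cdot D_Q+O(\epsi^3).
\end{equation}
Sum this over the $O(\epsi^{-3})$ squares that contribute. In a dimer configuration the left side adds up to the constant $\sum_w\tilde\varphi(w)-\sum_b\tilde\varphi(b)$. Since the dipoles are centred, it follows that $B^\epsi(\nabla\varphi)=O(\epsi^{1/2})$. By \eqref{eq:plancherel}, $k^TS_*(k)k=0$, and therefore
\begin{equation}\label{eq:transverse}
S_*(k)\,k=0,\qquad k^TS_*(k)=0 .
\end{equation}

\subsection{Isotropy}

The next lemma is where the angle between the mirrors is used. Let $n_j\in\RR^2$ be the unit vector of angle $j\pi/3$, and let $n_j^\perp$ be its image under the rotation by $\pi/2$.

\begin{lemma}\label{lem:angle}
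Let $f$ be bounded and continuous on $\RR^2\setminus\{0\}$. Suppose that for all $j\in\ZZ$ and $t>0$, the function $s\mapsto f(sn_j+tn_j^\perp)$ extends holomorphically from $s>0$ to $\Re s>0$, with modulus at most $C|s|/\Re s$. Then, on each circle about the origin, $f$ is a trigonometric polynomial of degree at most $2$.
\end{lemma}

\begin{proof}
Fix $y_0\in\RR$ and put
\[
g(\phi)=\int_\RR f(e^y\cos\phi,e^y\sin\phi)\,e^{-(y-y_0)^2}\ud y .
\]
If $\vartheta=\phi-j\pi/3$ lies in $(0,\pi/2)$, the substitution $t=e^y\sin\vartheta$ gives
\[
g(\phi)=\int_0^\infty f\bigl(t\cot\vartheta\;n_j+t\,n_j^\perp\bigr)\,e^{-(\log t-\log\sin\vartheta-y_0)^2}\,\frac{\ud t}{t}.
\]
On the strip $0<\Re\vartheta<\pi/2$, both $\sin\vartheta$ and $\cot\vartheta$ have positive real part, and
\[
\frac{|\cot\vartheta|}{\Re\cot\vartheta}\le\frac{1+|\sinh(2\Im\vartheta)|}{\sin(2\Re\vartheta)} .
\]
Since $|\Im\log\sin\vartheta|<\pi/2$, the Gaussian factor has bounded $L^1$ norm. So $g$ extends holomorphically to the strip, and $|g|\le Ce^{2|\Im\phi|}$ when $\pi/12\le\Re\vartheta\le5\pi/12$.

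As $j$ varies, these smaller strips cover the complex plane. The extensions agree on overlaps, because they agree on the real axis. Thus $g$ is entire, $2\pi$-periodic, and $O(e^{2|\Im\phi|})$. Its Fourier coefficients of order $|n|\ge3$ vanish.

The $n$th angular Fourier coefficient of $f$ is a bounded continuous function of $y$. For $|n|\ge3$ we have shown that its convolution with a Gaussian is zero, so it is zero.
\end{proof}

\begin{lemma}\label{lem:iso}
$S_*(k)=\kappa\,\Pi(k)$.
\end{lemma}

\begin{proof}
Let $R_\phi$ be the rotation of angle $\phi$ about the axis $(1,1,1)$. The six roots orthogonal to this axis form a regular hexagon. By lemma~\ref{lem:reg}(i) and Vitali's theorem, lemma~\ref{lem:angle} applies to the entries of $S_*$ on every plane orthogonal to the axis. So $\phi\mapsto S_*(R_\phi k)$ has degree at most $2$.

Take an orthonormal basis $u_{-1},u_0,u_1$ of $\mathbb C^3$ with $R_\phi u_j=e^{ij\phi}u_j$, and put
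\[
Y(\phi)=R_\phi^{-1}S_*(R_\phi k)R_\phi .
\]
Its entry $Y_{jl}$ contains only frequencies $n$ with $|n+j-l|\le2$. Also $R_{2\pi/3}\in W_0$, so $Y$ has period $2\pi/3$. Only the frequencies $0$ and $\pm3$ remain.

Let $Y'$ be the coefficient of frequency $-3$. Its only possible non-zero entries are $Y'_{1,0}$, $Y'_{1,-1}$ and $Y'_{0,-1}$. By \eqref{eq:transverse}, $Y'k=0$ and $k^*Y'=0$. Suppose that the three coordinates of $k$ in our basis are non-zero. Row $0$ then gives $Y'_{0,-1}=0$, column $0$ gives $Y'_{1,0}=0$, and row $1$ gives $Y'_{1,-1}=0$. The coefficient of frequency $3$ is the adjoint of $Y'$, so it vanishes too. Hence $Y$ is constant, and by continuity this holds for every $k\neq0$.

The same argument applies to the axis $(1,-1,-1)$. Rotations about these two axes generate $SO(3)$. Therefore $S_*(Rk)=RS_*(k)R^{-1}$ for all $R\in SO(3)$, and also for all $R\in O(3)$, since $W_0$ contains reflections. With \eqref{eq:transverse}, this forces $S_*(k)=h(|k|)\Pi(k)$ for a scalar function $h$. Lemma~\ref{lem:reg}(iii) gives $h=\kappa$.
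\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:second}]
Lemma~\ref{lem:iso} identifies every subsequential limit. This proves \eqref{eq:pinch} and, by \eqref{eq:plancherel}, the convergence of the covariance.

The left side of \eqref{eq:dipole} is $(2\pi)^{-3}\int_\TT e^{ik\cdot x}S(k)\ud k$. Decompose it with a smooth dyadic partition of unity, whose $j$th piece lives where $\dist(k,\Lambda^*)\asymp2^{-j}$. By \eqref{eq:roots}, each piece splits smoothly into boundedly many parts, on each of which three independent roots satisfy $|\sin s_\beta|\ge c2^{-j}$. One of the three has $|\beta\cdot x|\ge c|x|$. Integrate by parts four times in that direction, using lemma~\ref{lem:reg}(ii). The $j$th piece contributes
\[
O\bigl(2^{-3j}\min(1,(2^{-j}|x|)^{-4})\bigr).
\]
The same bound holds for the multiplier $\kappa\Pi$ on $\RR^3$, for all $j\in\ZZ$.

Thus, for both multipliers, the pieces with $2^{-j}|x|\notin[1/A,A]$ contribute $O(A^{-1}|x|^{-3})$. On the others, \eqref{eq:pinch} lets us replace $S$ by $\kappa\Pi$ at a cost $o(|x|^{-3})$. Away from the origin, the kernel of $\Pi$ is the Hessian of $1/(4\pi|x|)$. Letting $A\to\infty$ gives \eqref{eq:dipole}.
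\end{proof}

\section{Convergence of higher moments}\label{sec:higher}

We show that any limit of $B^\epsi(a)$ is the final value of a martingale with deterministic quadratic variation. The law of large numbers for the quadratic variation requires a mixing estimate that survives the scaling limit.

\subsection{Mixing at every scale}

\begin{proposition}\label{prop:mix}
Let $F$ be a real observable of range $r$. Let $G$ be an observable separated from the origin by a mirror at distance $R$ from the origin. Under $\mu$,
\[
|\Cov(F,G)|\le C\,(r/R)^{1/14}\,\|F\|_2\|G\|_2 .
\]
\end{proposition}

\begin{proof}
It suffices to prove this for $z>0$, for large $R/r$, and for centred $F$ with $\|F\|_2\le1$. Let $\sigma_F$ be the measure with density $S_F$ with respect to the Haar probability measure of $\TT$. Its mass is at most $1$. We shall use repeatedly that
\begin{equation}\label{eq:thin}
\int_AL_F^\beta\lesssim h\quad\text{if each circle of direction $\beta$ meets $A$ in a set of length at most $h$.}
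\end{equation}
Below, $\delta>0$ is small.

\medskip\noindent\emph{Step 1: $\sigma_F(|k|\le\delta/r)\lesssim\delta^{1/3}$.}
The difference between $F$ and its average over $W_0$ is a sum of boundedly many observables of range $r$ and bounded norm, each odd under some reflection. For each of these, \eqref{eq:odd} and \eqref{eq:thin} bound the mass of the ball by $C\delta$. So we may assume that $F$ is $W_0$-invariant.

Every $k$ satisfies $|\alpha\cdot k|\ge|k|$ for some root. Summing over dyadic shells, we only need to bound the mass of
\[
A_0=\{\delta/2\le r|k|\le\delta,\ |\alpha\cdot k|\ge|k|\}.
\]
Choose roots $\beta,\gamma$ with $\alpha\cdot\beta=\alpha\cdot\gamma=\beta\cdot\gamma=1$; the three are linearly independent. Put $\eta=\delta^{2/3}$ and
\[
A_1=A_0+[\eta,2\eta]\,\alpha/r,\qquad A_2=A_1+[0,\eta]\,\beta/r .
\]
The sets $A_0$, $A_1$, $A_2$ lie within $\delta/r$ of the origin, of the line $\RR\alpha$, and of the plane $\RR\alpha+\RR\beta$. So lines of direction $\alpha$, $\beta$, $\gamma$ respectively meet them in length $O(\delta/r)$.

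Apply \eqref{eq:even} with $k\in A_0$ and $k'=k+t\alpha/r$. Integrate over $k$ and average over $t\in[\eta,2\eta]$. This gives
\[
\sigma_F(A_0)\lesssim\frac{\eta^2}{\delta^2}\Bigl(\frac\delta\eta\,\sigma_F(A_1)+\delta\Bigr).
\]
Do the same from $A_1$ in the direction $\beta$, and from $A_2$ in the direction $\gamma$, with $t\in[0,\eta]$. In these two cases $s$ and $s'$ are both of order $\eta/r$, so
\[
\sigma_F(A_1)\lesssim\frac\delta\eta\,\sigma_F(A_2)+\delta,\qquad \sigma_F(A_2)\lesssim\frac\delta\eta+\delta .
\]
Hence $\sigma_F(A_2)\lesssim\delta^{1/3}$, then $\sigma_F(A_1)\lesssim\delta^{2/3}$, and finally $\sigma_F(A_0)\lesssim\delta^{1/3}$.

\medskip\noindent\emph{Step 2: $\sigma_F(|\sin s_\alpha|\le\delta/r)\lesssim\delta^{1/6}$ for every root $\alpha$.}
Step 1 handles the part of this set within $\sqrt\delta/r$ of $\Lambda^*$. At any other point, \eqref{eq:roots} provides a root $\beta\not\perp\alpha$ with $|\sin s_\beta|\ge c\sqrt\delta/r$. There \eqref{eq:any} gives $S_F\lesssim r\delta^{-1/2}L_F^\beta$. Circles of direction $\beta$ meet our set in length $O(\delta/r)$. By \eqref{eq:thin}, this part has mass $O(\sqrt\delta)$.

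\medskip\noindent\emph{Step 3.}
For $j\ge r$ let $f(j)=\|F\|^2_{M_j}$. By lemma~\ref{lem:multi}, $f$ is non-increasing. The reflection of $F$ in $M_j$ is $(\theta F)_{4j\alpha}$, so $f(j)$ is the average of $e^{2ijs_\alpha}S_{F,\theta F}$ over $\TT$. Average over $J\le j<2J$, and apply step 2 to $F$ and $\theta F$:
\[
f(2J)\lesssim\int_\TT\min\Bigl(1,\frac1{J|\sin s_\alpha|}\Bigr)\sqrt{S_FS_{\theta F}}\lesssim\delta^{1/6}+\frac r{J\delta}.
\]
The choice $\delta=(r/J)^{6/7}$ gives $f(2J)\lesssim(r/J)^{1/7}$. We conclude with \eqref{eq:CS}.
\end{proof}

\subsection{The limit is Gaussian}

By proposition~\ref{prop:subgauss}, every sequence $\epsi\to0$ has a subsequence along which the finite-dimensional marginals of $B^\epsi$ converge, with all moments, to those of a linear random field $B$. It satisfies $\|B(a)\|_q\le C_q\|a\|_{L^2}$, so it extends to all $a\in L^2$. Its covariance is $\kappa(a,\Pi a')$. In particular $B(a)=B(\Pi a)$ almost surely.

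Call a half-space $H$ \emph{admissible} if its boundary is orthogonal to a root. Let $\FF_H$ be generated by the $B(a)$ with $a$ supported in $H$. The reflection $\theta$ in $\partial H$, with linear part $\vec\theta$, acts on test fields by $a\mapsto-\vec\theta\,a\circ\theta$, and hence on polynomials in $B$.

The plane $\partial H$ is within $O(\epsi)$ of a rescaled mirror. So \eqref{eq:CS} and proposition~\ref{prop:mix} pass to the limit, first for smooth test fields supported away from $\partial H$, and then by $L^2$ continuity. For a real polynomial $F$ in variables $B(a)$ supported outside $H$, they give
\begin{equation}\label{eq:limRP}
\|\EE[F\mid\FF_H]\|_2^2\le\EE[F\,\theta F].
\end{equation}
If moreover the supports lie in a ball of radius $r$ at distance at least $R$ from $H$, then
\begin{equation}\label{eq:limmix}
\|\EE[F\mid\FF_H]-\EE F\|_2\le C(r/R)^{1/14}\|F\|_2 .
\end{equation}

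Fix a unit vector $n$ parallel to a root. Write points as $(t,y)$, with $t=n\cdot x$ and $y\in n^\perp$, and let $\FF_t$ be the $\sigma$-field of $\{n\cdot x\le t\}$. For $w\in L^2(n^\perp;\RR^3)$ put
\[
X_t^\delta(w)=\delta^{-1/2}B\bigl(w(y)\,\mathbf 1_{\{t<n\cdot x\le t+\delta\}}\bigr).
\]

\begin{lemma}\label{lem:bracket}
For every $\tau>0$, the variable $X=X_t^\delta(w)$ satisfies
\[
\lim_{\delta\to0}\bigl\|\EE[X^2\mid\FF_{t-\tau}]-\EE X^2\bigr\|_2=0,
\]
uniformly in $t$, and uniformly for $w$ in compact subsets of $L^2$.
\end{lemma}

\begin{proof}
Since $\|X^\delta_t(w)\|_4\le C\|w\|_{L^2}$, it suffices to treat a single bounded $w$ with compact support. Tile $n^\perp$ by squares $I$ of side $\eta$, with $\delta\le\eta\le\tau/100$. Put $X_I=X_t^\delta(w\mathbf 1_I)$, so that $X^2=\sum_{I,I'}X_IX_{I'}$.

Consider first the pairs of tiles whose centres are within $100\eta$. By \eqref{eq:limmix}, their total contribution is at most
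\[
C(\eta/\tau)^{1/14}\sum_{I,I'}\|w\mathbf 1_I\|\,\|w\mathbf 1_{I'}\|\le C(\eta/\tau)^{1/14}\|w\|^2 .
\]

Now take a pair whose centres differ by $u$, with $|u|>100\eta$. By \eqref{eq:limRP},
\[
\|\EE[X_IX_{I'}\mid\FF_{t-\tau}]\|_2^2\le\EE[X_I\,X_{I'}\,\theta X_I\,\theta X_{I'}].
\]
The four factors are supported within $2\eta$ of the corners of a rectangle with sides $u$ and $2\tau n$. There is a unit vector $n'$ parallel to a root with $n'\cdot n=1/2$ and $|n'\cdot u|\ge|u|/2$. So a plane orthogonal to $n'$ separates one factor, say $X'$, from the other three, and stays at distance at least $\eta$ from its support.

Apply \eqref{eq:limRP} to this plane, with reflection $\theta'$. The expectation of the four factors is at most $C\,\EE[X'\theta'X']^{1/2}$. The test field of $X'$ has $L^1$ norm $O(\sqrt\delta)$, and the kernel of $\Pi$ is bounded at distances larger than $\eta$. So $\EE[X'\theta'X']\to0$ as $\delta\to0$.

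For fixed $\eta$ there are finitely many pairs. Let $\delta\to0$, and then $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:gauss}
The field $B$ is Gaussian.
\end{proposition}

\begin{proof}
By linearity and density, it suffices to show that $B(a)$ is Gaussian when $a$ is smooth, compactly supported and divergence-free. Let $a_n=n\cdot a$. Define a harmonic function $\varphi_t$ on $\{n\cdot x>t\}$ by its Fourier transform in $y$:
\[
\hat\varphi_t(t',p)=-|p|^{-1}\,\hat a_n(t,p)\,e^{-|p|(t'-t)} .
\]
Its gradient is square integrable, and its normal derivative on the boundary is $a_n$. Hence
\[
a^t=(a-\nabla\varphi_t)\,\mathbf 1_{\{n\cdot x>t\}}
\]
is divergence-free on $\RR^3$. It is orthogonal to its mirror image in $\{n\cdot x=t\}$, because the supports are essentially disjoint. So \eqref{eq:limRP} gives $\EE[B(a^t)\mid\FF_t]=0$.

Extend $\varphi_t$ evenly across the plane. Then $a-a^t-\nabla\varphi_t$ is supported in $\{n\cdot x\le t\}$, and $B(\nabla\varphi_t)=0$. So $B(a-a^t)$ is $\FF_t$-measurable, and
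\[
\EE[B(a)\mid\FF_t]=B(a-a^t).
\]
This martingale equals $0$ for $t$ below the support of $a$, and $B(a)$ for $t$ above it.

Let $w_t=(a-\nabla\varphi_t)(t,\cdot)$. The formula for $\hat\varphi_t$ shows that $t\mapsto w_t$ is Lipschitz in $L^2(n^\perp)$, and that
\[
\bigl\|a^t-a^{t+\delta}-w_t\mathbf 1_{\{t<n\cdot x\le t+\delta\}}\bigr\|_{L^2}=O(\delta).
\]
On a grid $t_j=j\delta$, the martingale therefore has $O(1/\delta)$ non-zero increments, of the form
\[
\xi_j=\sqrt\delta\,X^\delta_{t_j}(w_{t_j})+O(\delta)\quad\text{in }L^4 .
\]
It follows that $\sum_j\EE\xi_j^4=O(\delta)$, so $\max_j|\xi_j|\to0$ in $L^2$.

The variables $X^\delta_{t_j}(w_{t_j})^2$ are bounded in $L^2$. By lemma~\ref{lem:bracket}, the covariance of two of them tends to $0$ uniformly when $|t_i-t_j|>2\tau$. So the variance of $\sum\xi_j^2$ has upper limit $O(\tau)$ for every $\tau>0$, and it tends to $0$. The mean of $\sum\xi_j^2$ is $\EE B(a)^2$.

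McLeish's theorem \cite{McL} states that sums of martingale differences are asymptotically Gaussian if the largest term tends to $0$ in $L^2$ and the sum of squares converges in probability to a constant. Here $\sum\xi_j=B(a)$ for every $\delta$, so $B(a)$ is Gaussian.
\end{proof}

Every subsequential limit is thus the Gaussian field of covariance $\kappa(a,\Pi a')$. To finish the proofs of theorems~\ref{thm:main} and~\ref{thm:dipole}, it remains to show that $\kappa>0$.

\section{Positivity of the amplitude}\label{sec:positive}

So far nothing excludes a gaseous phase, in which $\kappa$ would vanish. We rule it out by studying monomers. Let $m=\rho(v)$, which does not depend on $v$, and put
\[
K(v,v')=\langle\psi_v\psi_{v'}\rangle-m^2 .
\]
Let $\bar n$ be the probability of an edge, which tends to $1/4$ as $z\to0$. Let $P$ be the transition operator of simple random walk $(X_j)$ on $\GG$.

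\subsection{An infrared bound}

\begin{lemma}\label{lem:IR}
For $z>0$ and real $f\in\ell^2(\GG)$,
\[
\pm(f,Kf)\le\frac{1-2\bar n}4\,\bigl(f,(1\mp P)^{-1}f\bigr).
\]
\end{lemma}

\begin{proof}
Take either $\xi_e=\psi_b-\psi_w$ for all edges $e=bw$, or $\xi_e=i(\psi_b+\psi_w)$ for all edges. For real $t$, the polynomial $(1+t\xi_e)/\sqrt{1+t^2}$ is $[U_e]$ for a unitary matrix $U_e$. By lemma~\ref{lem:contr}, for finitely supported real $(t_e)$,
\[
\Bigl|\Bigl\langle\prod_e(1+t_e\xi_e)\Bigr\rangle\Bigr|^2\le\prod_e(1+t_e^2).
\]
Let $F=\sum t_e\xi_e$. In both cases $\xi_e^2=-2\psi_e$, and $\langle F\rangle$ is purely imaginary. Comparing the terms of second order gives
\[
\langle F^2\rangle-\langle F\rangle^2\le(1-2\bar n)\sum_et_e^2 .
\]
The left side is $\pm(f,Kf)$, where $f$ is the image of $(t_e)$ under the signed or unsigned incidence matrix. Since $K$ is bounded for $z>0$, the inequality extends to $(t_e)\in\ell^2$. The product of the incidence matrix with its transpose is $4(1\mp P)$. It remains to choose the $(t_e)$ of least norm for a given $f$.
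\end{proof}

The factor $1-2\bar n$, close to $1/2$, will be essential below.

\begin{proposition}\label{prop:ward}
If $m>0$ at $z=0$, then $\kappa>0$.
\end{proposition}

\begin{proof}
Take $\varphi\in C_c^\infty(\RR^3)$ equal to $1$ on the ball of radius $10$, and put
\[
Y=\sum_{e=bw}\psi_e\bigl(\tilde\varphi(w)-\tilde\varphi(b)\bigr).
\]
Let $\Psi$ be the average of $\psi_b-m$ over the black vertices with $|\epsi b|\le1$.

For $v\neq b$ we have $m=z\langle\psi_b\psi_v\rangle+\sum_{e\ni v}\langle\psi_b\psi_e\rangle$, and $\langle\psi_b\psi_v\rangle\le1$. So at $z=0$,
\[
\sum_{e\ni v}\langle\psi_b\psi_e\rangle=m\,\mathbf 1_{v\ne b},\qquad\sum_{e\ni v}\langle\psi_e\rangle=1 .
\]
Hence $\langle(\psi_b-m)Y\rangle=m\tilde\varphi(b)$, and $\langle\Psi Y\rangle=m$.

Take a fixed finite smooth partition of unity $(\chi_i)$ near the support of $\nabla\varphi$, with pieces of diameter at most $1$. Split $Y=\sum Y_i$ by giving the square $Q$ the weight $\chi_i(\epsi x_Q)$. By \eqref{eq:gradient},
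\[
Y_i=\epsi^{-1/2}B^\epsi(\chi_i\nabla\varphi)+O(1).
\]
Each $Y_i$ is separated from $\Psi$ by a mirror $M$, so $|\langle\Psi Y_i\rangle|\le\|\Psi\|_M\|Y_i\|_2$.

If $f$ is the uniform probability on the vertices of $\Psi$, then $\|\Psi\|_M^2=(f,K\theta f)$. The Green function of a three-dimensional periodic graph is $O(1/(1+|v-v'|))$. Since $\GG$ is bipartite, the kernels of $(1-P)^{-1}$ and $(1+P)^{-1}$ have the same modulus. So lemma~\ref{lem:IR}, applied to $f\pm\theta f$, gives $\|\Psi\|_M^2\lesssim\epsi$, uniformly in $z$.

Altogether $m\lesssim\sum_i\|B^\epsi(\chi_i\nabla\varphi)\|_2+\epsi^{1/2}$. Letting $\epsi\to0$ gives $m\lesssim\sqrt\kappa$.
\end{proof}

\subsection{Long-range order of monomers}

\begin{proposition}\label{prop:LRO}
At $z=0$ we have $m\ge1/20$.
\end{proposition}

Let $\varpi$ be the spectral measure of $P$ at a vertex, and let $\mathsf M_n=\int|\lambda|^n\ud\varpi$. The proposition follows from two estimates.

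\begin{lemma}\label{lem:three}
At $z=0$ we have $\EE\,\rho(X_0,X_3)\ge3/16$.
\end{lemma}

\begin{lemma}\label{lem:numbers}
$\sum_{n\ge3}\mathsf M_n\le1.48$.
\end{lemma}

\begin{proof}[Proof of proposition~\ref{prop:LRO}]
Let $z>0$ and fix a vertex $o$. On bounded operators commuting with the symmetries of $\GG$, the diagonal entry at $o$ is the trace per vertex, so it is cyclic. Write $P=P_+-P_-$ with positive and negative parts, and put $f_\pm=P_\pm^{3/2}\mathbf 1_o$. By lemma~\ref{lem:IR},
\[
\EE\,\rho(X_0,X_3)-m^2=(P^3K)(o,o)=(f_+,Kf_+)-(f_-,Kf_-)\le\frac{1-2\bar n}4\int\frac{|\lambda|^3}{1-|\lambda|}\,\ud\varpi .
\]
The integral is $\sum_{n\ge3}\mathsf M_n$. Letting $z\to0$ gives $m^2\ge\frac3{16}-\frac{1.48}8=\frac1{400}$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem:three}]
For distinct black vertices $b,b'$ and distinct white vertices $w,w'$, the usual switching of paths gives
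\begin{equation}\label{eq:switch}
\rho(b,b',w,w')\le\rho(b,w)\rho(b',w')+\rho(b,w')\rho(b',w).
\end{equation}
Indeed, superpose a matching of a finite graph $H$ and one of $H\setminus\{b,b',w,w'\}$. Each of the four vertices is an end of an alternating path, possibly trivial, and no such path joins two of them of the same colour. If $b$ is not joined to $w'$ and $b'$ is not joined to $w$, exchange the two matchings along the paths from $b$ and $w$. Otherwise do so along the paths from $b$ and $w'$. This is a weight-preserving injection, which proves \eqref{eq:switch}.

Now fix the middle edge $w_1b_1$ of the walk. By symmetry, $16\,\EE\rho(X_0,X_3)$ is the sum of $\rho(b,w)$ over the sixteen pairs with $b\sim w_1$ and $w\sim b_1$. Let $b_2w_1b_1w_2$ be the square containing the middle edge. For $b\neq b_1$ and $w\neq w_1$, put
\[
\pi(b,w)=\rho(b,w_1,b_1,w)=\EE[n_{bw_1}n_{b_1w}].
\]
This $3\times3$ array has row sums $1/4$. We split the sixteen pairs into three groups.

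\begin{itemize}
\item The seven pairs with $b=b_1$ or $w=w_1$, and the pair $(b_2,w_2)$, are edges. Together they contribute $8\cdot\frac14=2$.

\item In four further pairs, exactly one of $b=b_2$ and $w=w_2$ holds. By symmetry $\pi$ takes the same value $\pi_0$ on all four. If $b=b_2$, then $b_1$ may be matched to $w_1$ or to $w_2$, so
\[
\rho(b_2,w)\ge\rho(b_2,w_1,b_1,w)+\rho(b_2,w_2,b_1,w)=2\pi_0 .
\]
The case $w=w_2$ is the same. These pairs contribute at least $8\pi_0$.

\item On the last four pairs, $\pi$ sums to $2(\frac14-\pi_0)$. By \eqref{eq:switch}, $\rho(b,w)\ge4\pi(b,w)-\frac14$. These pairs contribute at least $1-8\pi_0$.
\end{itemize}
The total is at least $3$.
\end{proof}

\subsection{An explicit computation: proof of lemma~\ref{lem:numbers}}

Modulo the lattice generated by the vectors $(\pm2,\pm2,\pm2)$, the graph $\GG$ has six vertices. They are the cyclic shifts of $(\pm1,0,2)$. We label them $(j,\iota)$, where $j\in\ZZ/3\ZZ$ is the position of the odd coordinate and $\iota=\pm1$ is its value. The Fourier transform of the adjacency matrix is the Hermitian $6\times6$ matrix with zero diagonal blocks and
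\[
A(k)_{(j,\iota),(j+1,\iota')}=\exp\bigl(-i(\iota k_j+\iota'k_{j+1})\bigr).
\]

Put $u=\prod_j\cos2k_j$ and $x_j=\sin^22k_j$. Let $q_1,q_2,q_3$ be the elementary symmetric polynomials in the $x_j$, so that $u^2=1-q_1+q_2-q_3$. The characteristic polynomial of $A(k)/2$, which represents $2P$, is
\[
\chi(y)=y^6-3y^4-2uy^3+q_1y^2-q_3 .
\]
In the rest of this subsection, $\EE$ is the average over $k\in[0,\pi]^3$. The $x_j$ are independent, with $\EE x_j=1/2$ and $\EE x_j^2=3/8$. Given them, the sign of $u$ is uniform.

By Newton's identities, the sums of the second, fourth and sixth powers of the roots of $\chi$ are $6$, $18-4q_1$ and $54-18q_1+12u^2+6q_3$. Hence
\[
\mathsf M_2=\tfrac14,\qquad\mathsf M_4=\tfrac18,\qquad\mathsf M_6=\tfrac{39}{512}.
\]

Next we bound the Green function $g=\sum_{j\ge0}\mathsf M_{2j}=\int(1-\lambda)^{-1}\ud\varpi$. Write
\[
\Delta=\chi(2)=16(1-u)+4q_1-q_3=\Delta_0+d,
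\]
where $\Delta_0=4(1-u)(5+u)$ and $d=4q_2-5q_3\ge0$. Put $h=80-8u$. Then $\chi'(2)=\Delta+h+q_3$, and so
\begin{equation}\label{eq:green}
3g=\EE\frac{\chi'(2)}{\chi(2)}=1+\EE\frac h{\Delta_0}-\EE\frac{hd}{\Delta_0\Delta}+\EE\frac{q_3}\Delta .
\end{equation}
We bound the three expectations in turn.

First, $h/\Delta_0=3/(1-u)+5/(5+u)$. Watson's integral \cite{Watson} is
\[
\EE\frac1{1-u}=\frac{\Gamma(1/4)^4}{4\pi^3}=1.393203\ldots
\]
Also $\EE\frac5{5+u}=\EE\frac{25}{25-u^2}\le1+\frac{\EE u^2}{24}=1+\frac1{192}$. Thus $\EE[h/\Delta_0]\le5.1849$.

Second, the moments of the $x_j$ give
\[
\EE d=\tfrac{19}8,\qquad\EE[du^2]=\tfrac{43}{512},\qquad\EE d^2=\tfrac{4419}{512}.
\]
The even parts in $u$ of $h\Delta_0^2$ and $h\Delta_0$ are $32000+12800u^2+256u^4$ and $1600-192u^2$. Hence $\EE[hd]=190$, and
\[
\EE[hd\Delta_0\Delta]\le32000\cdot\tfrac{19}8+13056\cdot\tfrac{43}{512}+1600\cdot\tfrac{4419}{512}<91000 .
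\]
By the Cauchy--Schwarz inequality,
\[
\EE\frac{hd}{\Delta_0\Delta}\ge\frac{190^2}{91000}\ge0.3967 .
\]

Third, $1-u^2\ge\max_jx_j\ge q_3^{1/3}$ and $q_1\ge3q_3^{1/3}$. So
\[
\Delta\ge8(1-u^2)+3q_1\ge17q_3^{1/3}.
\]
By Jensen's inequality, $\EE[q_3/\Delta]\le(\EE q_3)^{2/3}/17=1/68\le0.0148$.

Inserting these bounds in \eqref{eq:green} gives $3g\le5.803$, so $g\le1.9344$.

It remains to bound the odd moments. We have $\mathsf M_3\le\sqrt{\mathsf M_2\mathsf M_4}\le0.1768$ and $\mathsf M_5\le\sqrt{\mathsf M_4\mathsf M_6}\le0.0976$. For $j\ge3$ we use $\mathsf M_{2j+1}\le(\mathsf M_{2j}+\mathsf M_{2j+2})/2$. With $2g\le\frac23\cdot5.803<3.86867$, this gives
\[
\sum_{n\ge3}\mathsf M_n\le\Bigl(g-\frac54\Bigr)+0.2744+\Bigl(g-\frac{11}8-\frac{39}{1024}\Bigr)<3.86867-2.38868<1.48 .
\]
This proves lemma~\ref{lem:numbers}. By propositions~\ref{prop:ward} and~\ref{prop:LRO} we have $\kappa>0$, which completes the proofs of theorems~\ref{thm:main} and~\ref{thm:dipole}.\qed

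\end{document}
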